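\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\usepackage[margin=1.2in]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{claim}{Claim}[section]
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\renewcommand{\theclaim}{\arabic{claim}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathcal H}
\newcommand{\EE}{\mathcal E}
\newcommand{\WW}{\mathcal W}
\newcommand{\eps}{\epsilon}
\newcommand{\ov}{\overline}
\newcommand{\td}{\widetilde}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\Diff}{Diff}

\begin{document}

\title[Canonical approximation in 3-manifolds]{Canonical approximation of cell-like maps and canonical collars in 3-manifolds}
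\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the cell-like self-maps of a closed $3$-manifold can be approximated by homeomorphisms in a way that is continuous in the map, and that they form a Hilbert manifold. In other words, the closure of the homeomorphism group is an absolute neighborhood retract in dimension three. Our main tool is a controlled approximation theorem for families of maps, whose constants do not depend on the parameter space.

We also prove that collars of tame surfaces in $3$-manifolds can be chosen locally continuously in the uniform topology. This yields a canonical Schoenflies theorem for tame $2$-spheres in $\R^3$, in which no collar has to be specified.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Overview}
A uniform limit of homeomorphisms of a closed manifold need not be injective. It is, however, \emph{cell-like}: each point preimage is non-empty and can be contracted within any of its neighborhoods. The converse is a basic result of geometric topology. Cell-like maps between manifolds can be approximated by homeomorphisms; this was shown by Siebenmann in dimensions at least five \cite{Sie}, and in dimension three it follows from a theorem of Armentrout \cite{Arm}, combined with McMillan's cellularity criterion \cite{McM} and the Poincar\'e Conjecture.

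The proofs of these theorems involve many choices. It is natural to ask whether the approximating homeomorphism can be made to depend continuously on the given map, and whether the space of cell-like self-maps is an absolute neighborhood retract (ANR). These questions come from the study of function spaces in the 1970s; see Haver's paper \cite{Hav} and the discussion of homeomorphism spaces in \cite{West}. The Schoenflies theorem raises a similar issue. Each tame embedding $S^2\to\R^3$ extends to an embedding of the ball, and one would like the extension to vary continuously with the embedding.

In this paper we answer these questions affirmatively in dimension three (Theorems~\ref{thm_CE} and~\ref{thm_Schoenflies}).

The questions share one difficulty. Local contractibility of homeomorphism groups allows one to make continuous choices over a parameter space one skeleton at a time. Each skeleton costs some precision, so this method gives no control when the dimension of the parameter space is unbounded, as it is for the nerves of fine covers of a function space. We will avoid this loss by making all choices in spaces that are actually weakly contractible, as opposed to contractible within a slightly larger space.

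\subsection{Background and setup}
Let $M$ be a closed, connected Riemannian manifold. We equip $C(M,M)$ with the uniform metric $d$. We denote by $\HH(M)$ the group of homeomorphisms and by $\ov\HH(M)$ its closure in $C(M,M)$. As recalled above, if $\dim M=3$, then $\ov\HH(M)$ is the space of cell-like self-maps. Our proofs will only use its definition as a closure.

The group $\HH(M)$ is locally contractible, by \v Cernavski\u\i{} \cite{Cer} and Edwards and Kirby \cite{EK}. It was shown to be an ANR for surfaces by Luke and Mason \cite{LM}, and for compact Hilbert cube manifolds by Ferry \cite{Fer} and Toru\'nczyk. For the closure, Haver proved homogeneity and a weak form of local contractibility \cite{Hav}, and Geoghegan and Henderson proved that $\ov\HH(M)\times\ell^2\cong\ov\HH(M)$ \cite{GH}. Note that the closure calls for estimates that remain uniform as a homeomorphism degenerates.

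The $\alpha$-approximation theorem of Chapman and Ferry \cite{CF} is a quantitative form of the approximation of a single map by a homeomorphism. It was carried over to dimension three by Jakobsche \cite{Jak}. Both proofs are based on Kirby's torus trick \cite{Kir}, which was adapted to $3$-manifolds by A.~J.~S.~Hamilton \cite{Ham}.

Next, let $\Sigma$ be a closed, connected surface and let $M$ be any $3$-manifold without boundary. A \emph{bicollar} of an embedding $e:\Sigma\to M$ is an embedding $\Sigma\times[-1,1]\to M$ that restricts to $e$ on $\Sigma\times\{0\}$. An embedding has a bicollar if and only if it is tame and two-sided. We write $\EE(\Sigma,M)$ for the space of these embeddings, with the uniform topology.

The canonical Schoenflies theorem of Gauld \cite{Gau} and the extension theorem of \cite{EK} apply to embeddings that are \emph{given together with} a collar, and they assert continuous dependence on this collar. Uniformly close elements of $\EE(\Sigma,M)$ do not come with related collars. Kister \cite{Kis} proved that any two sufficiently close elements differ by a small ambient homeomorphism, but his theorem does not provide a continuous choice of that homeomorphism.

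\subsection{Statement of the main results}
We begin with cell-like maps.

\begin{theorem}[Canonical approximation of cell-like maps]\label{thm_CE}
Let $M$ be a closed, connected $3$-manifold. Then:
\begin{enumerate}[label=(\alph*)]
\item There is a homotopy $\Phi_t:\ov\HH(M)\to\ov\HH(M)$, $t\in[0,1]$, such that $\Phi_0=\id$ and such that $\Phi_t(f)$ is a homeomorphism for all $f$ and all $t>0$. Moreover, $\sup_f d(\Phi_t(f),f)\to0$ as $t\to0$.
\item For some $\delta>0$, the space $\ov\HH(M)$ is a retract of its $\delta$-neighborhood in $C(M,M)$. In particular, it is an ANR.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor_Hilbert}
The space of cell-like self-maps of a closed, connected $3$-manifold $M$ is an $\ell^2$-manifold, and it is homeomorphic to $\HH(M)$.
\end{corollary}

Our second group of results concerns tame surfaces.

\begin{theorem}[Canonical collars]\label{thm_collars}
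Let $\Sigma$ be a closed, connected surface and $M$ a $3$-manifold without boundary. Every $e_0\in\EE(\Sigma,M)$ has a neighborhood $\WW$ such that:
\begin{enumerate}[label=(\alph*)]
\item There are bicollars $C_e:\Sigma\times[-1,1]\to M$ of the embeddings $e\in\WW$ that depend continuously on $e$.
\item There are homeomorphisms $g_e$ of $M$, supported in a fixed compact set, that depend continuously on $e\in\WW$ and satisfy $g_{e_0}=\id$ and $g_e\circ e_0=e$.
\end{enumerate}
Furthermore, $\EE(\Sigma,M)$ is an ANR.
\end{theorem}

\begin{theorem}[Canonical Schoenflies theorem]\label{thm_Schoenflies}
There is a map, continuous with respect to the uniform topologies, that assigns to every tame embedding $S^2\to\R^3$ an extension to an embedding $D^3\to\R^3$.
\end{theorem}

All of these results will be deduced from a local approximation theorem. To state it, we use the following notion.

\begin{definition}[$\delta$-inverse]\label{def_inverse}
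Let $M$ be a Riemannian $3$-manifold, let $U\subset M$ be open and let $L\subset U$ be compact. Consider a continuous map $f:N\to M$ from a $3$-manifold. A \textbf{$\delta$-inverse of $f$ over $(U,L)$} is a topological embedding $h:U\to N$ such that
\[ d(f(h(u)),u)<\delta\quad\text{for all } u\in U,\qquad f^{-1}(L)\subset h(U). \]
\end{definition}

\begin{theorem}[Controlled approximation of families, general form]\label{thm_main}
Let $M$ be a closed Riemannian $3$-manifold and let $K\subset \Int L\subset L\subset U\subset M$, where $K,L$ are compact and $U$ is open. For every $\eps>0$ there are a constant $\delta>0$ and an open set $V\supset K$ such that the following holds.

Let $N$ be a smooth $3$-manifold, $X$ a separable metrizable space and $f_\xi:N\to M$, $\xi\in X$, a family of continuous maps that is continuous in the uniform metric. Assume that each $f_\xi$ has a $\delta$-inverse over $(U,L)$. Then there is a continuous family of smooth embeddings $\iota_\xi:V\to N$ such that
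\[ d(f_\xi(\iota_\xi(v)),v)<\eps\qquad\text{for all } \xi\in X,\ v\in V. \]
\end{theorem}

The point of this theorem is that $\delta$ depends neither on $X$ nor on $N$. No relation is assumed between the $\delta$-inverses of different maps $f_\xi$.

\subsection{A sketch of the proof, and further discussion}
We reduce Theorem~\ref{thm_main} to the case in which the parameter space is a simplicial complex, of arbitrary dimension. We then make the maps into diffeomorphisms over one small handle of $M$ at a time. This handle induction follows the scheme of \cite{Kir,Sie,CF}: the maps are pulled back to a punctured torus, the punctures are filled in, and the universal cover of the result is compressed and inserted into $N$.

For families, the critical operations are the filling of the punctures and the final insertion. Both require a continuous family of $2$-spheres within prescribed open sets, which are only approximately spherical shells and may have very complicated topology. Our key observation is that such a set has a canonical \emph{hull}, obtained by filling in its compact holes. The hull is confined to the same shell as the original set, and its essential spheres form a weakly contractible space, by a theorem of Hatcher. So the spheres can be selected over any complex with no loss of precision. All remaining choices are made using the known homotopy types of diffeomorphism groups, and they need no control at all.

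To construct collars, we map one side of a tame surface to $\Sigma\times\R$. The first component of this map extends the inverse of the embedding. The second component is a reparameterization of the distance to the surface, which grows so slowly that its level sets are interleaved with the levels of some collar. Theorem~\ref{thm_main} then applies over longer and longer portions of $\Sigma\times\R$, with improving precision.

Our arguments are specific to dimension three, and they do not address wild surfaces.

\section{Organization of the paper}
Section~\ref{sec_prelim} introduces families of $3$-manifolds and lists the results that we quote. In Section~\ref{sec_spheres} we prove the selection result for spheres. The hypotheses of the handle induction are collected in Section~\ref{sec_apa}. The induction step has two stages, which occupy Sections~\ref{sec_model} and~\ref{sec_step}; the second uses only the statement of the first. Section~\ref{sec_proofs} contains the proofs of the results stated above.

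\section{Conventions}
Unless they are called smooth, maps and embeddings are only assumed to be continuous. An embedding between $3$-manifolds without boundary is open, by invariance of domain. The letter $B$ always denotes a countable, locally finite simplicial complex, with no bound on its dimension. A subscript $b\in B$ indicates the restriction to the fiber over $b$.

A condition of the form $\delta\le\ov\delta(\delta')$ means that $\delta>0$ is smaller than a positive constant depending on $\delta'$. Such constants may also depend on the fixed sets and charts in $M$. They never depend on $B$, on $N$ or on the maps under consideration.

\section{Preliminaries}\label{sec_prelim}

\subsection{Families of $3$-manifolds}
\begin{definition}[Family]
A \textbf{family} over $B$ is a Hausdorff space $E$ with a map $E\to B$ and an atlas of charts over $B$ onto open subsets of $B\times\R^3$. The transition maps are required to be smooth in the fiber direction, with all fiber derivatives continuous. An \textbf{isomorphism} of families is a homeomorphism over $B$ that, together with its inverse, has the same regularity.
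\end{definition}

The fibers need not be compact, and a family need not be locally trivial. Using bump functions, a neighborhood of any compact subset of $E$ can be mapped to some $\R^n$ in such a way that each fiber is smoothly embedded. Nearest point projection between nearby fibers then shows that every compact subset of a fiber has a neighborhood that is isomorphic to a product. We use these product neighborhoods, together with the $C^\infty$-topology, to topologize the set of closed, smooth, unparameterized surfaces in the fibers of $E$.

Together with smooth isotopy extension, product neighborhoods also imply the following. Suppose that $Q_b\subset E_b$ are compact, connected domains with non-empty boundary, and that the surfaces $\partial Q_b$ and their inward coorientations depend continuously on $b$. Then the $Q_b$ form a locally trivial smooth bundle.

\subsection{Quoted results}
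We will freely use the uniqueness of smooth structures on $3$-manifolds \cite{Moi,Mun} and the fact that a bicollared $2$-sphere in $\R^3$ bounds a ball \cite{Bro}. We also need the following theorems.

\begin{theorem}[Smale \cite{Sma}, Hatcher \cite{Hat83}]\label{q_Smale}
The inclusion $O(3)\to\Diff(S^2)$ is a homotopy equivalence, and $\Diff(D^3\ \mathrm{rel}\ \partial)$ is contractible.
\end{theorem}

So every smooth $S^2$-bundle over $B$ bounds a smooth $D^3$-bundle. Moreover, every isomorphism between collar neighborhoods of the boundaries of two $D^3$-bundles agrees near the boundary with an isomorphism of these bundles.

\begin{theorem}[Hatcher \cite{Hat81}; see also {\cite[Section 3]{BBS}}]\label{q_spheres}
Let $P_1,P_2$ be compact, orientable, irreducible $3$-manifolds whose boundaries are connected surfaces of positive genus. Then the space of smooth, unparameterized $2$-spheres in the interior of $P_1\#P_2$ that do not bound a ball is weakly contractible.
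\end{theorem}

\begin{theorem}[Waldhausen \cite{Wal}, Hatcher \cite{Hat76,Hat83}, Ivanov \cite{Iva}]\label{q_Haken}
For $k=0,1,2$, the inclusion of $\Diff(D^k\times T^{3-k}\ \mathrm{rel}\ \partial)$ into the space of self-homotopy equivalences of $D^k\times T^{3-k}$ relative to the boundary is a weak homotopy equivalence.
\end{theorem}

\begin{theorem}[\v Cernavski\u\i{} \cite{Cer}, Edwards--Kirby \cite{EK}]\label{q_EK}
Let $M$ be a manifold without boundary.
\begin{enumerate}[label=(\alph*)]
\item If $M$ is closed, then there are a neighborhood $\mathcal U$ of $\id\in\HH(M)$ and a homotopy $\Lambda_\tau:\mathcal U\to\HH(M)$ with $\Lambda_0(g)=\id$, $\Lambda_1(g)=g$ and $\Lambda_\tau(\id)=\id$.
\item Let $C\subset O\subset M$, with $C$ compact and $O$ open. To every embedding $w:O\to M$ close to the inclusion in the compact-open topology, one can continuously assign a homeomorphism $\wh w$ of $M$ that equals $w$ on $C$ and is supported in a fixed compact subset of $O$. If $w$ is the inclusion, then $\wh w=\id$.
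\end{enumerate}
\end{theorem}

\begin{theorem}[Kister \cite{Kis}]\label{q_Kister}
Let $e\in\EE(\Sigma,M)$ and $\eta>0$. Every $e'\in\EE(\Sigma,M)$ that is sufficiently close to $e$ is of the form $g\circ e$, for a homeomorphism $g$ of $M$ that moves points by less than $\eta$.
\end{theorem}

Recall that a map is a \emph{Serre microfibration} if each homotopy lifting problem for a disk can be solved on some initial time-interval $[0,t_0]$, $t_0>0$.

\begin{lemma}[Weiss {\cite[Lemma 2.2]{Wei}}]\label{q_Weiss}
A Serre microfibration with weakly contractible fibers is a Serre fibration. In particular, it has a section if its base is a CW complex.
\end{lemma}

\section{Selecting spheres}\label{sec_spheres}
The next proposition turns the existence of a spherical shell in each individual fiber into a continuous family of spheres. The spheres stay in the original shells, regardless of the dimension of $B$.

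\begin{proposition}[Sphere selection]\label{prop_spheres}
Let $E$ be a family over $B$, let $O\subset O'\subset E$ be open and let $q:O'\to S^2$ be continuous. Assume that for every $b\in B$ there is an embedding $h:S^2\times\R\to E_b$ such that
\begin{equation}\label{eq_shell}
 h(S^2\times\{0\})\subset O_b\subset h(S^2\times(-1,1))\subset O'_b\subset h(S^2\times\R)
\end{equation}
and such that $q\circ h$ has non-zero degree on $S^2\times\{0\}$.

Then there is a continuous family of smooth $2$-spheres $S_b\subset E_b$ with the following property. For every $b$ and every $h$ as above, $S_b$ lies in the shell $h(S^2\times(-1,1))$ and separates its two ends.
\end{proposition}

\begin{proof}
Call a compact set $D\subset O'_b$ \emph{enclosed} if its frontier in $E_b$ lies in $O_b$. Define the \emph{hull} $\wh O_b$ to be the union of the interiors of all enclosed sets. Clearly $O_b\subset\wh O_b$. A product neighborhood carries an enclosed set to enclosed sets in the nearby fibers. So $\wh O:=\cup_b\wh O_b$ is open in $E$.

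For the next two claims we fix $b$ and $h$, and we write $A:=h(S^2\times(-1,1))$.

\begin{claim}\label{cl_hull}
We have $\wh O_b\subset A$. Moreover, any compact set $D\subset A$ whose frontier lies in $\wh O_b$ is contained in $\wh O_b$.
\end{claim}

\begin{proof}
The sets $h(S^2\times[1,\infty))$ and $h(S^2\times(-\infty,-1])$ are connected and miss the frontier of every enclosed set. They cannot be contained in an enclosed set, because the latter is a compact subset of $h(S^2\times\R)$. So they are disjoint from all enclosed sets, which proves the first assertion. For the second, cover the frontier of $D$ by the interiors of finitely many enclosed sets $D_i$. Then $D\cup\bigcup_iD_i$ is enclosed and contains $D$ in its interior.
\end{proof}

We call a smooth sphere in $\wh O_b$ \emph{essential} if $q$ has non-zero degree on it. By Claim~\ref{cl_hull}, this holds if and only if it separates the ends of $A$.

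\begin{claim}\label{cl_contr}
The space of essential spheres in $\wh O_b$ is weakly contractible.
\end{claim}

\begin{proof}
This space is non-empty, since $O_b$ contains a neighborhood of $h(S^2\times\{0\})$ that is homeomorphic, and hence diffeomorphic, to $S^2\times\R$. Two disjoint essential spheres cobound a compact, connected subset of $A$, which lies in $\wh O_b$ by Claim~\ref{cl_hull}. So all essential spheres lie in the same component of $\wh O_b$.

Consider a compact family of essential spheres. Choose a compact, connected, smooth domain $W\subset\wh O_b$ whose interior contains all of them. Add to $W$ those components of $A\setminus W$ that are relatively compact in $A$. By Claim~\ref{cl_hull} we still have $W\subset\wh O_b$.

Identify $A$ with the complement of two points in $S^3$. Then $S^3\setminus W$ has exactly two components $C_1,C_2$, one for each of these points. Set $P_i:=S^3\setminus C_i$. Since $P_i$ and $C_i$ are connected, so is $\partial P_i$. After drilling small unknotted tunnels into $W$ near its boundary, we may assume that both $\partial P_i$ have positive genus. Every smooth sphere in $\Int P_i$ bounds a ball on the side that does not contain $C_i$, so $P_i$ is irreducible. Cutting along an essential sphere shows that $W=P_1\#P_2$. Finally, a sphere in $W$ bounds a ball in $W$ if and only if it does not separate $C_1$ from $C_2$, that is, if and only if it is not essential. So by Theorem~\ref{q_spheres} the given family can be contracted through essential spheres in $W$.
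\end{proof}

Let $\mathcal S$ be the space of pairs $(b,S)$, where $S\subset\wh O_b$ is an essential sphere. We verify that $\mathcal S\to B$ is a Serre microfibration. Consider a map from a disk to $\mathcal S$ and a homotopy of its projection to $B$. The union of the corresponding spheres is compact. So, for a short time, we can move the spheres along the homotopy by nearest point projection, as in Section~\ref{sec_prelim}. They remain in the open set $\wh O$, and they remain essential because $q$ is continuous. The proposition now follows from Claims~\ref{cl_hull} and~\ref{cl_contr} and Lemma~\ref{q_Weiss}.
\end{proof}

\section{A priori assumptions}\label{sec_apa}
We now describe the conditions that will be preserved by the handle induction. Fix $M,U,L$ as in Theorem~\ref{thm_main}.

\begin{definition}[A priori assumptions]\label{def_apa}
Let $V\subset L$ be open in $M$ and let $\delta>0$. A continuous map $f:B\times N\to M$ satisfies the \textbf{a priori assumptions for $(V,\delta)$} if:
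\begin{enumerate}[label=(A\arabic*)]
\item\label{A1} The map $(b,n)\mapsto(b,f_b(n))$ is an isomorphism of families from $f^{-1}(V)$ to $B\times V$.
\item\label{A2} Each $f_b$ has a $\delta$-inverse $h$ over $(U,L)$ such that $f_b\circ h=\id$ on $V$.
\end{enumerate}
We refer to \ref{A1} by saying that $f$ is \textbf{exact} over $V$.
\end{definition}

Since $h$ is injective and points of $V$ have only one preimage under $f_b$, these assumptions imply
\begin{equation}\label{eq_exact}
 f_b(h(u))\in V\quad\Longrightarrow\quad f_b(h(u))=u .
\end{equation}

In the next two sections we fix $k\in\{0,1,2,3\}$, set $m:=3-k$, and use a smooth chart to identify $\R^3=\R^k\times\R^m$ with an open subset of $\Int L$. We denote its points by $(x,y)$, where a coordinate in $\R^0$ has norm $0$. Define
\[ \nu(x,y):=\max\{|x|-2,\,|y|\},\qquad \Xi:=\{1<\nu<4\}. \]
The sublevel sets of $\nu$ are convex, and radial projection identifies $\Xi$ with $S^2\times(1,4)$ in such a way that $\nu$ becomes the second coordinate.

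If $k\le2$, then we set $Y:=\R^k\times S^m$, where $S^m=\R^m\cup\{\infty\}$ carries a round metric. If $k=3$, then we set $Y:=\R^3$. In both cases we define
\[ V_*:=\{|x|>3\}\cup\{|y|<\tfrac12\}\subset Y. \]
Our goal is to pass from exactness over $\{|x|>1\}$ to exactness over $V_*\cap\R^3$, which contains the core $\R^k\times\{0\}$ of the handle.

\section{Inductive step: construction of a model}\label{sec_model}
In this section we construct a family of self-maps of $Y$ that is exact over $V_*$ and that is a copy of the given family over the shell $\Xi$.

\begin{proposition}[Existence of a model]\label{prop_model}
If
\[ \delta'>0,\qquad \delta\le\ov\delta(\delta'), \]
then the following holds.

Assume that $f:B\times N\to M$ satisfies the a priori assumptions for $(V,\delta)$, where $V\supset\{|x|>1\}$. Then there are a continuous map $F:B\times Y\to Y$ and an isomorphism of families $\theta:f^{-1}(\Xi)\to F^{-1}(\Xi)$ such that:
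\begin{enumerate}[label=(\alph*)]
\item $F\circ\theta=f$.
\item $F_b^{-1}(V_*)=V_*$, and $F_b=\id$ on $V_*$.
\item For every $b$ and every $h$ as in \ref{A2} there is a homeomorphism $G$ of $Y$ such that $G=\id$ on $V_*$, $d(F_b\circ G,\id)<\delta'$, and $G=\theta_b\circ h$ on $\{2\le\nu\le3\}$.
\end{enumerate}
\end{proposition}

\begin{proof}
If $k=3$, then $\Xi\subset V$, and we can take $F_b=G=\id$ and $\theta_b=f_b$. So assume that $k\le2$.

\medskip
\textit{Step 1: Auxiliary maps.}
The objects in this step do not depend on $f$.

The torus $T^m=\R^m/\Z^m$ minus a point can be immersed into $S^m$ \cite{Hir}. By restricting such an immersion to the complement of a closed disk, we obtain an immersion of the punctured torus all of whose point preimages are finite. We may assume that $\infty$ lies in its image. Let $P\subset T^m$ consist of the puncture and the preimages of $\infty$. We obtain an immersion $\alpha_0:T^m\setminus P\to\R^m$. Pick a preimage $p$ of $\infty$. After rescaling $\R^m$, there is a smooth closed disk $\Delta\subset T^m$ with $\Delta\cap P=\{p\}$ that is mapped diffeomorphically onto $\{|y|\ge1\}\cup\{\infty\}$. Set
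\[ Z:=\R^k\times T^m,\qquad \alpha:=\id\times\alpha_0:\R^k\times(T^m\setminus P)\to\R^3 . \]

Choose disjoint open disks $\Delta_a$ around the points $a\in P$, such that $\Delta_p\subset\Delta$ is mapped into $\{|y|>5\}\cup\{\infty\}$ and all other $\Delta_a$ are disjoint from $\Delta$. Let $Z^\circ:=\{|x|<2\}\times\bigcup_a\Delta_a$. Fix a continuous map $\chi:Z\to Z$ that equals the identity outside $Z^\circ$, collapses each cell $\{|x|\le1\}\times\{a\}$ to the point $(0,a)$, and maps the complement of these cells homeomorphically onto $Z\setminus(\{0\}\times P)$. We denote by $\rho$ the distance to $\{0\}\times P$ in the flat metric on $Z$.

Let $\td\Delta\subset\R^m$ be a lift of $\Delta$. By the uniqueness of smoothly embedded disks, there is a diffeomorphism $\beta_0:\R^m\to\{|y|>\frac12\}\cup\{\infty\}$ that agrees on $\td\Delta$ with the lift of $\alpha_0$, and that has the form
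\[ \beta_0(w)=\Big(\frac12+\frac1{|w|}\Big)\frac{Rw}{|w|},\qquad R\in O(m), \]
for large $|w|$. Choose a smooth function $\lambda:\R^m\to(0,1]$ that equals $1$ on $\td\Delta$ and tends to $0$ at infinity, and define the smooth embedding
\[ \beta:\R^k\times\R^m\to Y,\qquad\beta(x,w):=(\lambda(w)x,\beta_0(w)). \]
Its image is the complement of $\{|y|\le\frac12\}$, and it is uniformly continuous on $\{|x|\le3\}$.

We will use the following property of $\beta$. Let $\Psi$ be a continuous self-map of $\R^3$ that equals the identity on $\{|x|\ge3\}$, maps $\{|x|\le3\}$ into itself and moves points by at most $C<\infty$. Then the displacement of $\beta\Psi\beta^{-1}$ at $\beta(x,w)$ tends to $0$ as $w\to\infty$, at a rate that only depends on $C$. Therefore
\begin{equation}\label{eq_compress}
 \text{$\beta\Psi\beta^{-1}$ extends continuously by the identity to all of $Y$.}
\end{equation}

Lastly, fix $r>0$ so small that $\{\rho\le10r\}$ is a disjoint union of embedded balls in $Z^\circ$, and that $\beta$ takes any two points of $\{|x|\le3\}$ at distance at most $10r$ to points at distance less than $\delta'/2$. From now on we assume
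\[ \delta\le\ov\delta(r). \]

\medskip
\textit{Step 2: Pulling back to the punctured torus.}
Consider the space
\[ \{(b,n,z)\in B\times N\times(\R^k\times(T^m\setminus P))\;:\;f_b(n)=\alpha(z)\}. \]
Its projection to $B\times N$ is a local homeomorphism, so it is a family. By \ref{A1}, the part on which $z$ has $|x|>1$ is isomorphic, via $(b,n,z)\mapsto(b,z)$, to an open subset of $B\times(\{|x|>1\}\times T^m)$. Gluing along this isomorphism gives a family $E^0$ with a map $f^0:E^0\to Z$, which records the point $z$. It is exact over $\{|x|>1\}$. Set $f^1:=\chi\circ f^0$.

\begin{claim}\label{cl_pull}
Every $h$ as in \ref{A2} induces an embedding $h^1:\{\rho>r\}\to E^0_b$ with
\[ d(f^1_b\circ h^1,\id)<r,\qquad (f^1_b)^{-1}\{\rho\ge2r\}\subset h^1\{\rho>r\}, \]
and with $f^1_b\circ h^1=\id$ on $\{|x|>2\}$.
\end{claim}

\begin{proof}
The set $\chi^{-1}\{\rho\ge r\}\cap\{|x|\le1\}$ is compact and lies in the domain of $\alpha$. Let $Q$ be a compact neighborhood of this set in the domain of $\alpha$. If $\delta$ is small, then for each $z\in Q$ there is a unique point $z'$ near $z$ with $\alpha(z')=f_b(h(\alpha(z)))$, and $d(z,z')$ is as small as we wish. Define $h^0(z):=(b,h(\alpha(z)),z')$ for $z\in Q$. For $z\in\{|x|>1\}$ define $h^0(z):=(b,z)$. These definitions agree on the overlap, by \ref{A2}. So we obtain a continuous map $h^0$ on $\chi^{-1}\{\rho>r\}$.

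Suppose that $h^0(z_1)=h^0(z_2)$, and let $z'$ be the image of this point under $f^0$. If $z'\in\{|x|>1\}$, then $z_1=z'=z_2$, by \eqref{eq_exact}. Otherwise $z_1,z_2\in Q$ are both near $z'$, and $\alpha(z_1)=\alpha(z_2)$ because $h$ is injective. So again $z_1=z_2$. Hence $h^0$ is an embedding.

Now consider a point of $E^0_b$ whose image $z'$ under $f^0$ lies in $\chi^{-1}\{\rho\ge2r\}$. If $z'\in\{|x|>1\}$, then this point is $h^0(z')$. Otherwise it is of the form $(b,n,z')$. As $f_b(n)=\alpha(z')\in L$, we have $n=h(u)$ for some $u$ that is $\delta$-close to $\alpha(z')$. So $u=\alpha(z)$ for some $z\in Q\cap\chi^{-1}\{\rho>r\}$ near $z'$, and then $(b,n,z')=h^0(z)$.

Since $\chi$ is uniformly continuous, $h^1:=h^0\circ\chi^{-1}$ has the desired properties.
\end{proof}

\medskip
\textit{Step 3: Filling in the punctures.}
By Claim~\ref{cl_pull} we have
\begin{multline*}
 h^1\{\rho=5r\}\subset(f^1_b)^{-1}\{4r<\rho<6r\}\subset h^1\{3r<\rho<7r\}\\
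 \subset(f^1_b)^{-1}\{2r<\rho<8r\}\subset h^1\{r<\rho<9r\}.
\end{multline*}
So we may apply Proposition~\ref{prop_spheres} near each point $(0,a)$, $a\in P$, where $q$ is the composition of $f^1$ with the radial projection. We obtain continuous families of spheres $S_{a,b}\subset E^0_b$. For any choice of $h$, the bicollared sphere $(h^1)^{-1}(S_{a,b})$ bounds a ball $I_a\subset\{\rho<7r\}$ that contains the $3r$-ball around $(0,a)$.

Let $W_b:=h^1(Z\setminus\bigcup_a\Int I_a)$. This is the closure of the component of $E^0_b\setminus\bigcup_aS_{a,b}$ that contains $(f^1_b)^{-1}\{\rho\ge8r\}$. So it is independent of $h$. Its part over $\{|x|\le3\}$ is compact, and its part over $\{|x|>2\}$ is trivialized by $f^1$. Hence the $W_b$ form a smooth bundle. Using Theorem~\ref{q_Smale}, we cap off its boundary by $D^3$-bundles, and we call the resulting bundle $E^2$.

Let $\kappa:Z\to Z$ be a radial map that collapses each component of $\{\rho\le8r\}$ to its center and that equals the identity on $\{\rho\ge9r\}$. Define $f^2:E^2\to Z$ to be $\kappa\circ f^1$ on $W_b$ and constant on each cap. Then $f^2$ is continuous and exact over $\{|x|>2\}$. By coning, the restriction of $h^1$ to $Z\setminus\bigcup_a\Int I_a$ extends to a homeomorphism $h^2:Z\to E^2_b$. It satisfies
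\begin{equation}\label{eq_h2}
 d(f^2_b\circ h^2,\id)\le10r,\qquad f^2_b\circ h^2=\id\ \text{ on }\{|x|>2\}.
\end{equation}

\medskip
\textit{Step 4: Unwrapping.}
By \eqref{eq_h2}, the part of $E^2$ over $\{|x|\le3\}$ is a smooth bundle with fiber $D^k\times T^m$. On each fiber, $f^2$ is a homotopy equivalence relative to the boundary, and it is a diffeomorphism near the boundary. By Theorem~\ref{q_Haken} and induction over the skeleta of $B$, the map $f^2$ is homotopic, relative to the part over $\{|x|\ge3\}$, to a map $H:E^2\to Z$ that defines an isomorphism $E^2\to B\times Z$. We need no bound on the size of this homotopy.

Let $\td E\to E^2$ be the pullback of the covering $\R^3\to Z$ by $f^2$, and let $\td f:\td E\to\R^3$ be the induced map. Lifting the homotopy gives a $\Z^m$-equivariant map $\td H:\td E\to\R^3$, which defines an isomorphism $\td E\to B\times\R^3$. For any choice of $h$, let $\td h:\R^3\to\td E_b$ be the lift of $h^2$ with $d(\td f_b\circ\td h,\id)\le10r$. The maps
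\[ \Psi_b:=\td f_b\circ\td H_b^{-1},\qquad \Gamma:=\td H_b\circ\td h \]
commute with $\Z^m$, equal the identity on $\{|x|\ge3\}$ and map $\{|x|\le3\}$ into itself. So their displacements are bounded, and for $\Psi_b$ the bound is locally uniform in $b$. By \eqref{eq_compress}, the maps
\[ F_b:=\beta\Psi_b\beta^{-1},\qquad G:=\beta\Gamma\beta^{-1} \]
extend by the identity to a continuous map $F:B\times Y\to Y$ and to a homeomorphism $G$ of $Y$.

Both maps send the set $\beta\{|x|\le3\}$ into itself and equal the identity on its complement. This set is disjoint from $V_*$. So assertion (b) holds, and $G=\id$ on $V_*$. Since $\Psi_b\circ\Gamma=\td f_b\circ\td h$, our choice of $r$ gives $d(F_b\circ G,\id)<\delta'$.

\medskip
\textit{Step 5: The isomorphism $\theta$.}
Let $u\in\{1<|y|<4\}$. There is a unique $z\in\R^k\times\Delta$ with $\alpha(z)=u$. Its lift $\td z\in\R^k\times\td\Delta$ satisfies $\beta(\td z)=u$. As $z\notin Z^\circ$, the maps $\chi,\kappa$ and the capping do not affect the points over $z$. So we have bijections
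\[ f_b^{-1}(u)\cong(f^2_b)^{-1}(z)\cong\td f_b^{-1}(\td z)\xrightarrow{\ \beta\circ\td H_b\ }F_b^{-1}(u). \]
Together they form an isomorphism of families over $\{1<|y|<4\}$. Over the points that also satisfy $|x|>3$, this isomorphism is given by $f$ itself, because $\td H=\td f$ there. By \ref{A1} and assertion (b), we can therefore extend it by $f$ over all of $\{|x|>3\}$. Let $\theta$ be its restriction over $\Xi$. Then assertion (a) holds.

It remains to check that $G(u)=\theta_b(h(u))$ if $2\le\nu(u)\le3$. If $|x|>3$, then both sides equal $u$. Otherwise $2\le|y|\le3$. In this case $h^2(z)=(b,h(u),z')$, where $z'\in\R^k\times\Delta$ is near $z$, and $\td h(\td z)$ is the lift of this point over $\R^k\times\td\Delta$. So both sides equal $\beta(\td H_b(\td h(\td z)))$.
\end{proof}

\section{Inductive step: extension of the exact region}\label{sec_step}
We now cut a ball out of $N$, depending on the parameter, and replace it by the corresponding ball of the model.

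\begin{proposition}[Extending exactness over a handle]\label{prop_handle}
If
\[ \delta'>0,\qquad\delta\le\ov\delta(\delta'), \]
then the following holds.

Assume that $f:B\times N\to M$ satisfies the a priori assumptions for $(V,\delta)$, where $V\supset\{|x|>1\}$. Set
\begin{equation}\label{eq_Vprime}
 V':=\big(V\setminus\{\nu\le4\}\big)\cup\big(V_*\cap\R^3\big).
\end{equation}
Then there is a map $f':B\times N\to M$ that satisfies the a priori assumptions for $(V',\delta')$. At every point at which $f$ and $f'$ differ, both values lie in $\{\nu<3\}$.
\end{proposition}

\begin{proof}
Apply Proposition~\ref{prop_model} with a sufficiently small constant in place of $\delta'$. We may assume that $\delta\le\delta'$, and that the maps $f_b\circ h$ and $F_b\circ G$ move any point that lies in $\{\nu\le4\}$, or whose image does, by less than $\frac1{10}$ in the Euclidean metric and by less than $\delta'$ in the metric of $M$. Then
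\begin{multline*}
 h\{\nu=2.5\}\subset f_b^{-1}\{2.4<\nu<2.6\}\subset h\{2.2<\nu<2.8\}\\
 \subset f_b^{-1}\{2<\nu<3\}\subset h\{1.5<\nu<3.5\}.
\end{multline*}
So Proposition~\ref{prop_spheres}, applied to $E=B\times N$ and $q=f/|f|$, yields a continuous family of smooth spheres $S_b\subset N$.

For any choice of $h$, the sphere $h^{-1}(S_b)$ bounds a ball $I$ with $\{\nu\le2.2\}\subset I\subset\{\nu<2.8\}$. Set $D_b:=h(I)\subset N$ and $D'_b:=G(I)\subset Y$. These are balls bounded by the smooth spheres $S_b$ and $\theta_b(S_b)$. They are independent of $h$, since they are the sides of these spheres that contain the non-empty sets $f_b^{-1}\{\nu<2\}$ and $F_b^{-1}\{\nu<2\}$. By the same description, they form smooth $D^3$-bundles $D,D'$ over $B$. Near $S_b$ we have $\theta_b=G\circ h^{-1}$, so $\theta$ matches their inner sides. By Theorem~\ref{q_Smale} there is an isomorphism $\Theta:D\to D'$ that agrees with $\theta$ near the boundary. Define
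\[ f':=\begin{cases}F\circ\Theta&\text{on }D,\\ f&\text{elsewhere,}\end{cases}
\qquad h':=\begin{cases}\Theta_b^{-1}\circ G&\text{on }I,\\ h&\text{on }U\setminus I.\end{cases} \]
Then $f'$ is continuous, and $f(D),f'(D)\subset\{\nu<3\}$. The map $h'$ is an embedding with the same image as $h$. Moreover, $f'_b\circ h'$ equals $F_b\circ G$ on $I$ and $f_b\circ h$ elsewhere. So $h'$ is a $\delta'$-inverse of $f'_b$ over $(U,L)$.

It remains to verify the conditions that involve $V'$. Over $V\setminus\{\nu\le4\}$ nothing has changed. Next, suppose that $u\in U$ and that one of the points $u$, $f'_b(h'(u))$ lies in $V_*\cap\R^3$. We claim that these two points coincide. If $u\in I$, then this follows from assertions (b) and (c) of Proposition~\ref{prop_model}. If $u\notin I$, then neither point lies in $\{\nu\le1\}$. Since
\[ (V_*\cap\R^3)\setminus\{\nu\le1\}\subset\{|x|>3\}\subset V, \]
the claim follows from \ref{A2} and \eqref{eq_exact}.

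So $f'_b\circ h'=\id$ on $V'$, and $f'_b$ maps $(f'_b)^{-1}(V')$ bijectively to $V'$. Near each point of $(f')^{-1}(V')$, the map $f'$ is given by $\Theta$ or by the exact part of $f$, so it is a local isomorphism. This proves \ref{A1} and \ref{A2}.
\end{proof}

\section{Proofs of the main results}\label{sec_proofs}

\subsection{Controlled approximation of families}
\begin{proof}[Proof of Theorem~\ref{thm_main}]
We first treat the case $X=B$.

Choose a fine smooth triangulation of $M$ and a subcomplex that contains $K$, lies in $\Int L$ and has simplices of diameter less than $\eps/4$. List its simplices $\sigma_1,\ldots,\sigma_J$ in order of non-decreasing dimension. We construct charts $\varphi_j:\R^3\to\Int L$ and open sets $V_j\supset\sigma_1\cup\ldots\cup\sigma_j$, beginning with $V_0=\emptyset$.

Suppose that $V_{j-1}$ is given, and let $k=\dim\sigma_j$. Then $\sigma_j\setminus V_{j-1}$ is a compact subset of the open simplex. Parameterize the open simplex by $\R^k$ in such a way that this compact set lies in $\{|x|<1\}$. Extend the parameterization to a tubular neighborhood $\varphi_j:\R^k\times\R^{3-k}\to\Int L$. If the radius function of this neighborhood is small enough, then:
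\begin{itemize}
\item $\varphi_j\{|x|>1\}\subset V_{j-1}$,
\item the image of $\varphi_j$ has diameter less than $\eps/4$ and misses $\sigma_1,\ldots,\sigma_{j-1}$,
\item charts that belong to distinct simplices of the same dimension have disjoint images.
\end{itemize}
Define $V_j$ from $V_{j-1}$ by \eqref{eq_Vprime}, using the chart $\varphi_j$. Then $V_j\supset\sigma_1\cup\ldots\cup\sigma_j$, as desired.

Set $\delta_J:=1$. For $j=J,\ldots,1$ let $\delta_{j-1}:=\ov\delta(\delta_j)$ be the constant of Proposition~\ref{prop_handle} for the chart $\varphi_j$. Take $\delta:=\delta_0$ and $V:=V_J$. These choices do not involve $B$, $N$ or $f$.

By hypothesis, $f$ satisfies the a priori assumptions for $(\emptyset,\delta_0)$. After $J$ applications of Proposition~\ref{prop_handle} we obtain a map $f^J$ that is exact over $V$. In the course of this process, the value at a given point changes at most once for each $k\in\{0,1,2,3\}$, and each time by less than $\eps/4$. So $f$ and $f^J$ differ pointwise by less than $\eps$, and we can let $\iota_b$ be the inverse of $f^J_b$ over $V$.

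Now let $X$ be arbitrary. Choose a compact set $L'$ with $K\subset\Int L'\subset L'\subset\Int L$. Let $2\delta$ and $V$ be given by the first case for $(K,L',U,\eps/2)$. Embed $M$ into a Euclidean space, and let $\Pi$ be the projection of a tubular neighborhood onto $M$. Choose a countable, star-finite open cover $\{X_i\}$ of $X$ such that $f_\xi$ varies by less than $\eta$ on each $X_i$, and pick points $\xi_i\in X_i$. Let $B$ be the nerve of this cover and let $\omega:X\to B$ be the map given by a subordinate partition of unity. For $b\in B$ with barycentric coordinates $(b_i)$ set
\[ f^*_b:=\Pi\Big(\sum_ib_if_{\xi_i}\Big). \]
For small $\eta$, this map is well-defined and is $C\eta$-close to each $f_{\xi_i}$ with $b_i>0$, where $C$ only depends on $M$. Likewise, $f^*_{\omega(\xi)}$ is $C\eta$-close to $f_\xi$. So if $\eta$ is small enough, then a $\delta$-inverse of $f_{\xi_i}$ over $(U,L)$ is a $2\delta$-inverse of $f^*_b$ over $(U,L')$. The first case gives embeddings $\iota^*_b$, and $\iota_\xi:=\iota^*_{\omega(\xi)}$ has the desired property provided that $C\eta<\eps/2$.
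\end{proof}

\subsection{Cell-like maps}
\begin{proof}[Proof of Theorem~\ref{thm_CE}]
For $f\in C(M,M)$ let $s(f)$ be the distance from $f$ to $\HH(M)$. Note that $d$ is invariant under precomposition with homeomorphisms. So if $g\in\HH(M)$ and $d(f,g)<\delta$, then $g^{-1}$ is a $\delta$-inverse of $f$ over $(M,M)$.

Let $\mathcal U$ and $\Lambda$ be as in Theorem~\ref{q_EK}(a). Choose a decreasing sequence $\eps_n\to0$ such that $\mathcal U$ contains the $2\eps_1$-ball around $\id$. Apply Theorem~\ref{thm_main} with $K=L=U=N=M$ and invert the resulting embeddings, which are diffeomorphisms. We obtain a decreasing sequence $\delta_n>0$ and continuous maps
\[ R_n:\{s<\delta_n\}\longrightarrow\HH(M),\qquad d(R_nf,f)<\eps_n. \]
Choose a strictly decreasing sequence $t_n\to0$ with $t_n<\delta_{n+1}$. If $t=(1-\tau)t_n+\tau t_{n+1}$ for some $\tau\in[0,1]$, and if $s(f)\le t$, then we set
\[ \Phi(f,t):=\Lambda_\tau\big(R_{n+1}f\circ(R_nf)^{-1}\big)\circ R_nf\in\HH(M). \]
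These definitions agree at the endpoints of the intervals. The argument of $\Lambda_\tau$ is $2\eps_n$-close to $\id$, and $\Lambda_\tau(\id)=\id$. So $d(\Phi(f,t),f)\to0$ as $t\to0$, uniformly in $f$. Hence $\Phi$ extends continuously to $\{(f,t):s(f)\le t\le t_1\}$ if we set $\Phi(f,0):=f$.

Assertion (a) holds for $\Phi_t(f):=\Phi(f,t_1t)$. The map $f\mapsto\Phi(f,s(f))$ retracts $\{s<t_1\}$ onto $\ov\HH(M)$. Since $C(M,M)$ is an ANR, this proves assertion (b).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor_Hilbert}]
By Theorem~\ref{thm_CE}, the space $\ov\HH(M)$ is an ANR in which $\HH(M)$ is homotopy dense. So $\HH(M)$ is an ANR as well, and the inclusion is a homotopy equivalence. Both spaces are separable and completely metrizable, and both are homeomorphic to their products with $\ell^2$ \cite{Geo,GH}. The product of a separable, completely metrizable ANR with $\ell^2$ is an $\ell^2$-manifold \cite{Tor}, and homotopy equivalent $\ell^2$-manifolds are homeomorphic \cite{Hen}.
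\end{proof}

\subsection{Tame surfaces}
\begin{proof}[Proof of Theorem~\ref{thm_collars}]
Use a bicollar of $e_0$ to identify a closed neighborhood of $e_0(\Sigma)$ with $\ov N:=\Sigma\times[-2,2]$. We give $\ov N$ the product smooth structure and a product Riemannian metric, and we denote its interior by $N$. Let $\WW$ be a small neighborhood of $e_0$. For $e\in\WW$, the surface $e(\Sigma)$ lies in $\Sigma\times(-\frac12,\frac12)$ and divides $\ov N$ into an upper and a lower side. Let $\sigma_e:\ov N\to\R$ be the signed distance to $e(\Sigma)$, taken to be positive on the upper side. It is jointly continuous on $\WW\times\ov N$.

Next, embed $\Sigma$ into a Euclidean space, let $\Pi$ be the projection of a tubular neighborhood onto $\Sigma$, and let $\mathrm{pr}:\ov N\to\Sigma$ be the projection to the first factor. The function $(e,e(x))\mapsto x-\mathrm{pr}(e(x))$ is continuous and small on a closed subset of $\WW\times\ov N$. Let $\zeta$ be a small Tietze extension of it. Then
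\[ \pi_e:=\Pi\big(\mathrm{pr}+\zeta(e,\cdot)\big):\ov N\to\Sigma \]
is jointly continuous and satisfies $\pi_e\circ e=\id$.

We will construct collars on the upper side. Fix a decreasing sequence $\eps_n\to0$, where $\eps_1<10^{-2}$ will be chosen small below. For $n\ge1$ view $\Sigma\times[n-5,n+5]$ as a subset of the product of $\Sigma$ with a long circle. Let $\delta_n\le\eps_n$ be the constant of Theorem~\ref{thm_main} for $\eps_n$ and
\[ K_n=\Sigma\times[n-2,n+2],\quad L_n=\Sigma\times[n-3,n+3],\quad U_n=\Sigma\times(n-4,n+4). \]
Define
\[ u_0:=-5,\qquad \eta_i:=\tfrac1{10}\min\{\delta_n\;:\;1\le n\le u_i+6\},\qquad u_{i+1}:=u_i+\eta_i. \]
Then $\eta_i$ is non-increasing and $u_i\to\infty$.

By an \emph{upper collar} of $e$ we mean an embedding $\gamma:\Sigma\times[0,1]\to N$ with $\gamma(\cdot,0)=e$ that maps $\Sigma\times(0,1]$ to the upper side. We call a tuple $1=s_0>s_1>\ldots>s_j>0$ \emph{admissible} for $e$ if there are an upper collar $\gamma$ and numbers $1>\tau_0>\ldots>\tau_{j-1}>0$ such that for all $i<j$
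\begin{align}
 \sigma_e(\gamma(x,\tau))<s_i,\quad d(\pi_e(\gamma(x,\tau)),x)<\eta_i &\qquad\text{on }\Sigma\times[0,\tau_i],\label{eq_adm1}\\
 \sigma_e\circ\gamma>s_{i+1}&\qquad\text{on }\Sigma\times\{\tau_i\}.\label{eq_adm2}
\end{align}

\begin{claim}\label{cl_levels}
There are continuous functions $s_i:\WW\to(0,2^{-i}]$ such that the tuple $(s_0(e),\ldots,s_j(e))$ is admissible for $e$, for all $e\in\WW$ and all $j$.
\end{claim}

\begin{proof}
Admissibility is an open condition on $(e,s_1,\ldots,s_j)$. Indeed, by Theorem~\ref{q_Kister} we can carry a collar of $e$ to a collar of any nearby embedding by a small ambient homeomorphism.

Set $s_0\equiv1$, and suppose that $s_0,\ldots,s_j$ have been constructed. Given $e$, choose $\gamma,\tau_0,\ldots,\tau_{j-1}$ as above. Since $\sigma_e\circ e=0$ and $\pi_e\circ e=\id$, the bounds \eqref{eq_adm1} hold for $i=j$ if $\tau_j$ is small enough. Then \eqref{eq_adm2} holds for $i=j$ and all sufficiently small $s_{j+1}$. So the admissible values of $s_{j+1}$ form a non-empty interval with left endpoint $0$, and each such value remains admissible near $e$. A partition of unity now produces the function $s_{j+1}$.
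\end{proof}

Let $\psi_e:(0,\infty)\to\R$ be the piecewise linear function with $\psi_e(s_i(e))=u_i$ that is constant on $[1,\infty)$. Set $t_e:=\psi_e\circ\sigma_e$ on the open upper side and $t_e:=\infty$ elsewhere. Write $f_e:=(\pi_e,t_e)$. Let $f^n_e:N\to\Sigma\times[n-5,n+5]$ be obtained from $f_e$ by truncating its second component. This map extends to a jointly continuous map on $\WW\times\ov N$, so it depends continuously on $e$ in the uniform metric.

\begin{claim}\label{cl_collar_inverse}
The map $f^n_e$ has a $\delta_n$-inverse over $(U_n,L_n)$.
\end{claim}

\begin{proof}
Choose $j$ with $u_{j-3}>n+5$, and choose $\gamma,\tau_i$ for the tuple $(s_0(e),\ldots,s_j(e))$. We first observe that for $i<j$
\begin{equation}\label{eq_interleave}
 \{0<\sigma_e\le s_{i+1}\}\subset\gamma(\Sigma\times(0,\tau_i)).
\end{equation}
To see this, join a point of the left-hand side to $e(\Sigma)$ by a shortest segment. This segment stays on the upper side, it misses $\gamma(\Sigma\times\{\tau_i\})$ by \eqref{eq_adm2}, and it ends in $\gamma(\Sigma\times[0,\tau_i))$. So it lies entirely in the latter set.

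Let $\tau(u)$ be piecewise linear with $\tau(u_i)=\tau_i$, and define $h(x,u):=\gamma(x,\tau(u))$ on $U_n$. If $u\in[u_i,u_{i+1}]$, then \eqref{eq_adm1} and \eqref{eq_interleave} give $s_{i+2}<\sigma_e(h(x,u))<s_i$, and hence $u_i<t_e(h(x,u))<u_{i+2}$. Together with the second bound in \eqref{eq_adm1}, this shows that $f^n_e\circ h$ moves $(x,u)$ by at most $3\eta_i<\delta_n$.

Conversely, consider a point that is mapped into $L_n$, and choose $i$ such that $t_e\in[u_{i+1},u_{i+2}]$ at this point. By \eqref{eq_interleave} it is of the form $\gamma(x,\tau)$ with $\tau<\tau_i$, and by \eqref{eq_adm1} we have $\tau>\tau_{i+2}$. So it lies in $h(U_n)$.
\end{proof}

Theorem~\ref{thm_main} now gives embeddings $\iota^n_e:K_n\to N$, continuous in $e\in\WW$, such that $f_e\circ\iota^n_e$ is $\eps_n$-close to the inclusion. Our next task is to join them.

Let $n\ge2$, and let $h$ be as in Claim~\ref{cl_collar_inverse}. The embedding $h^{-1}\circ\iota^n_e$ moves points by less than $\frac1{10}$, so its image contains $\Sigma\times[n-\frac32,n+\frac32]$. The same bound on the displacement holds for $h^{-1}\circ\iota^{n-1}_e$ on $\Sigma\times[n-1,n+1]$. Therefore
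\[ w^n_e:=(\iota^n_e)^{-1}\circ\iota^{n-1}_e \]
is defined on $\Sigma\times[n-1,n+1]$. It depends continuously on $e$ and moves points by less than $2\eps_{n-1}$.

Apply Theorem~\ref{q_EK}(b) in $\Sigma\times\R$, using the same assignment for all $n$ up to translation. If $\eps_1$ is small enough, then we obtain homeomorphisms $\wh w^n_e$ that depend continuously on $e$, equal $w^n_e$ on $\Sigma\times[n-\frac14,n+\frac14]$ and are supported in $\Sigma\times(n-\frac12,n+\frac12)$. Their displacement is less than $\frac1{20}$, and it tends to $0$ as $n\to\infty$, uniformly in $e$. Set
\[ c_e:=\iota^n_e\circ\wh w^n_e\qquad\text{on }\Sigma\times[n-\tfrac14,n+\tfrac54],\qquad n\ge2. \]
On the overlap of the $n$-th and the $(n+1)$-st piece, both formulas give $\iota^n_e$. So $c_e$ is well-defined on $\Sigma\times[2,\infty)$. The map $f_e\circ c_e$ moves $(x,u)$ by less than $\frac1{10}$, and by an amount that tends to $0$ uniformly as $u\to\infty$. In particular, two points with the same image under $c_e$ lie in a common piece. It follows that $c_e$ is injective.

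Define $C_e(x,\tau):=c_e(x,2/\tau)$ for $\tau\in(0,1]$ and $C_e(x,0):=e(x)$. We check joint continuity at $\tau=0$. Suppose that $(e_l,x_l,\tau_l)\to(e,x,0)$, and let $v\in\ov N$ be an accumulation point of $C_{e_l}(x_l,\tau_l)$. Along this sequence the values of $t_{e_l}$ tend to $\infty$. As $s_i\le2^{-i}$, we get $\sigma_e(v)=0$. We also have $\pi_e(v)=x$. Hence $v=e(x)$. So the $C_e$ are upper collars that depend continuously on $e$. The same construction on the lower side completes the proof of assertion (a).

For assertion (b), shrink $\WW$ and apply Theorem~\ref{q_EK}(b) to the embeddings $C_e\circ C_{e_0}^{-1}$, with $O=C_{e_0}(\Sigma\times(-1,1))$ and $C=e_0(\Sigma)$.

Being an ANR is a local property. So for the last assertion we may assume that $M$ is the closed manifold $\Sigma\times S^1\supset\ov N$ and that $\WW$ is open. By assertion (b), the map $g\mapsto g\circ e_0$ has a continuous right inverse over $\WW$. Hence $\WW$ is homeomorphic to a retract of an open subset of $\HH(M)$, which is an ANR by Corollary~\ref{cor_Hilbert}.
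\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_Schoenflies}]
Let $\mathcal B$ be the space of embeddings $D^3\to\R^3$ whose restriction to $S^2$ is tame. The restriction map $\mathcal B\to\EE(S^2,\R^3)$ is surjective by the Schoenflies theorem, and it has local sections by Theorem~\ref{thm_collars}(b). Two embeddings in the same fiber have the same image. So the group of homeomorphisms of $D^3$ that fix $S^2$ pointwise acts simply transitively on each fiber, and the restriction map is a principal bundle for this group. The group is contractible by the Alexander trick, and the base is metrizable. Therefore the bundle has a continuous section \cite{Dol}.
\end{proof}

\end{document}
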